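\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\II}{\mathrm{II}}

\begin{document}

\title[L\'evy--Gromov inequality on K\"ahler manifolds]{On the L\'evy--Gromov inequality and the best Sobolev constant on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The L\'evy--Gromov inequality compares a manifold of positive Ricci curvature with the round sphere that has the same Ricci bound. We prove that for K\"ahler manifolds whose Ricci curvature is at least that of $\CP^m$, this sphere can be replaced by the smaller one that has the volume of $\CP^m$, and by no smaller sphere. This determines the best constant in the critical Sobolev inequality for this class of manifolds in every dimension $m\geq2$.
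\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g,J)$ be a closed connected K\"ahler manifold of complex dimension $m\geq 2$ with
\begin{equation}\label{ric}
\Ric\geq 2(m+1)g ,
\end{equation}
and consider the critical Sobolev inequality
\begin{equation}\label{sob}
\|\psi\|_{\frac{2m}{m-1}}^2\leq A\|\nabla\psi\|_2^2+\|\psi\|_2^2,\qquad \psi\in W^{1,2}(M),
\end{equation}
where the norms are taken with respect to the volume measure normalized to have mass one. Equality holds in \eqref{ric} for the Fubini--Study metric on $\CP^m$ of holomorphic sectional curvature $4$, whose volume is $\pi^m/m!$.

Inequality \eqref{sob} is controlled by the isoperimetric profile
$$I_M(v)=\inf\Big\{\frac{|\partial\Omega|}{|M|}:\ \Omega\subset M,\ |\Omega|=v|M|\Big\},\qquad 0<v<1.$$
Write $I_\kappa=\sqrt\kappa\, I_1$ for the profile of the round sphere $\mathbb S^{2m}_\kappa$ of curvature $\kappa$. The L\'evy--Gromov inequality \cite{Gr} says that
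$$I_M\geq I_{K_*},\qquad K_*=\frac{2m+2}{2m-1},$$
and it yields \eqref{sob} with $A=1/(m(m-1)K_*)$, see Ilias \cite{Il} and also \cite{BV}. These results do not use the complex structure, and they are optimal among Riemannian manifolds.

Some other comparison theorems are known to improve in the K\"ahler case. The first eigenvalue is at least $4(m+1)$, which is its value on $\CP^m$. Zhang \cite{Zh}, extending the work of Fujita \cite{Fu} on K\"ahler--Einstein metrics, proved that
\begin{equation}\label{zhang}
|M|\leq\pi^m/m!,
\end{equation}
with equality only if $M$ is holomorphically isometric to $\CP^m$. For isoperimetry, however, the geodesic balls of $\CP^m$ cannot serve as a model. The K\"ahler--Einstein product $\CP^1\times\CP^{m-1}$ has $I_M(1/2)\leq\sqrt{(m+1)/2}$, which is less than the value $m\sqrt{2^{1/m}-1}$ given by a geodesic ball. One is led to the following problem:

\smallskip
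{\it what is the best comparison sphere, and what is the best constant in \eqref{sob}, for K\"ahler manifolds satisfying \eqref{ric}?}
\smallskip

Baudoin and Munteanu \cite{BM} improved the Riemannian Sobolev constants for all subcritical exponents, and further results were obtained by Chakraborty \cite{Ch} and by Chakraborty, Wang and Wu \cite{CWW}. The constants in \cite{BM,CWW} come from integral identities for the Euler--Lagrange equation, and at the critical exponent they reduce to the Riemannian one. Better estimates, and the critical case, are raised as open problems in \cite{CWW}, where it is conjectured that \eqref{sob} holds with $A=1/(2(m^2-1))$. A small improvement of the comparison sphere follows by inserting the diameter bounds of \cite{Liu,BM} in the theorem of B\'erard, Besson and Gallot \cite{BBG}.

In this paper we solve the problem for all $m\geq2$. Define $K=K_m$ by
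\begin{equation}\label{K}
K^m=2^{2m+1}\Big/\binom{2m}{m},\qquad\text{that is,}\qquad |\mathbb S^{2m}_K|=|\CP^m| .
\end{equation}
Bishop's theorem, applied to $\CP^m$, shows that $K>K_*$.

\begin{theorem}\label{Thm1}
Let $M$ be a closed connected K\"ahler manifold of complex dimension $m\geq2$ satisfying \eqref{ric}. Then
$$I_M(v)>I_K(v)\qquad\text{for all } 0<v<1.$$
On $\CP^m$ this fails if $K$ is replaced by any larger number.
\end{theorem}

\begin{corollary}\label{Cor}
Under the same assumptions \eqref{sob} holds with
$$A=\frac{1}{m(m-1)K}=\frac1{m(m-1)}\Big(2^{-2m-1}\binom{2m}{m}\Big)^{1/m}.$$
This is the smallest admissible constant on $M$ if and only if $M$ is holomorphically isometric to $\CP^m$.
\end{corollary}

For $m=2$ the best constant is thus $\sqrt3/8$, while the Riemannian constant is $1/4$ and the conjectured one is $1/6$. In every dimension it lies strictly between these two values, so the conjecture of \cite{CWW} has to be corrected at the critical exponent. It is remarked in the introduction of the preprint version of \cite{BM} that Obata's theorem rules out an improvement at this exponent. But that theorem only identifies the minimizers for the Yamabe value of $A$, and gives no information about smaller values. We do not determine the infimum of $I_M(v)$ at a fixed $v$, nor the best subcritical constants.

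The proof belongs to the family of arguments of Obata \cite{Ob} and Jerison--Lee \cite{JL}: one integrates the divergence of a vector field built from tensors that vanish on the model. The coefficients of the field depend on the gradient of the solution, a device used for the critical $p$-Laplace equation by Ou \cite{Ou}. The particular field that we need is due to Xiao and Zhou \cite{XZ}, who applied it to a Green function and obtained a new proof of \eqref{zhang}. We apply it to a Dirichlet problem on each side of an isoperimetric hypersurface, as Ros \cite{Ros} did with Reilly's formula. The main difficulty is that the boundary term contains the normal curvature in the direction $J\nu$, on which there is no pointwise information. We show that its contribution is bounded by a linear term, which has opposite signs on the two sides, and a quadratic term, which is controlled by the second variation of area.

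We shall use the following standard facts about the isoperimetric problem. The function $I_M$ is continuous, $I_M(v)=I_M(1-v)$, and by \cite{BeMe}
\begin{equation}\label{small}
\lim_{v\to0}I_M(v)/I_\kappa(v)=\big(|\mathbb S_\kappa^{2m}|/|M|\big)^{1/(2m)} .
\end{equation}
For each $v$ there is an open minimizer $\Omega$. Its boundary is the union of a smooth hypersurface $\Sigma$ of constant mean curvature and a closed singular set of dimension at most $2m-8$, see \cite{Mo}. A point of $\partial\Omega$ nearest to a point of $M\setminus\partial\Omega$ lies in $\Sigma$, see \cite{Gr}. There are cut-off functions $0\leq\eta_i\leq1$ on $M$ that vanish near the singular set, tend to $1$ away from it, and satisfy
\begin{equation}\label{cut}
\int_M|\nabla\eta_i|^2+\int_\Sigma|\nabla\eta_i|^2\to0,
\end{equation}
see the construction in \cite{MR}. Finally, suppose that $I_M\geq I$ near $v$, with equality at $v$, for a $C^2$ function $I$. The first and second variations in the directions $\eta_i\nu$, where $\nu$ is the outer unit normal, give (see \cite{BP,Ba})
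\begin{equation}\label{var}
\operatorname{tr}\II=I'(v),\qquad \frac1{|\Sigma|}\int_\Sigma\big(|\II|^2+\Ric(\nu,\nu)\big)\leq-I(v)I''(v).
\end{equation}
Our convention is $\II(V,V')=\langle\nabla_V\nu,V'\rangle$.

Section 2 contains the integral inequality for one side of $\Sigma$ and the estimates for the sphere $\mathbb S^{2m}_K$. In Section 3 we estimate the boundary term and prove Theorem \ref{Thm1} and Corollary \ref{Cor}.

\section{Preliminaries}

In the first part of this section we bound the volume of either side of $\Sigma$ by an integral over $\Sigma$. In the second part we bound the corresponding volume in the sphere from below. Throughout,
$$N=m-1,\qquad n=2m-1,\qquad \delta=K-K_*.$$
For $h\in\mathbb R$ we let $Q=Q(h)>0$ be the solution of
\begin{equation}\label{Q}
h=Q-\frac1{mQ}.
\end{equation}

\subsection{The vector field and the integral inequality}
For $\sigma\geq0$ put $\xi=1+\sigma$ and $\tau=1/\xi$. A dot denotes $d/d\sigma$. Define
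\begin{equation}\label{YaZ}
Y=\sum_{i=0}^N\xi^i,\qquad a=\tau Y,\qquad Z=2\dot Y-Na=\sigma\sum_{i=1}^Ni(m-i)\xi^{i-2},
\end{equation}
and $B=Z/N$. From $\sigma Y=\xi^m-1$ we get
\begin{equation}\label{id1}
\begin{gathered}
\sigma a=\xi^N-\tau,\qquad \sigma\dot Y=m\xi^N-Y,\\
2Z+\sigma\dot Z=N\big[(m+1)\xi^{N-1}-a-\tau^2\big],
\end{gathered}
\end{equation}
and
\begin{equation}\label{id2}
a+\sigma\dot a=\xi^{N-1}(N+\tau^m),\qquad \sigma\ddot Y=\xi^{N-1}\gamma,\qquad Z+\sigma\dot Z=\xi^{N-1}\gamma_1,
\end{equation}
where
$$\gamma=2\sum_{i=0}^Ni(1-\tau^{N-i})\leq N(N-1),\qquad \gamma_1=\gamma+N(1-\tau^m)\leq N^2 .$$

Indices refer to a frame $\frac12(e_i-\sqrt{-1}Je_i)$, where $\{e_i,Je_i\}$ is orthonormal, and repeated indices are summed. Thus $f_{i\bar i}=\Delta f/4$, $f_if_{\bar i}=|\nabla f|^2/4$, and \eqref{ric} reads $R_{i\bar j}\geq(m+1)\delta_{ij}$. We write $\dv X=\re X_{j,\bar j}$.

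Let $u>0$ solve $\Delta u=4Nu$ in an open subset of $M$, and put $f=-\frac1N\log u$. Then
\begin{equation}\label{eqf}
f_{i\bar i}=N\sigma-1,\qquad\text{where }\sigma=f_if_{\bar i}.
\end{equation}
The critical set of $f$ has measure zero, because $\Delta f\neq0$ there. Away from it we introduce the tensors
$$D_{ij}=f_{ij}+f_if_j,\qquad E_{i\bar j}=f_{i\bar j}-\sigma\delta_{ij}+\frac\xi\sigma f_if_{\bar j},$$
the second of which is trace free. The vector fields
$$D_j=D_{ij}f_{\bar i},\qquad E_j=E_{j\bar i}f_i=f_{j\bar i}f_i+f_j,\qquad X_j=aD_j+BE_j-Yf_j$$
are smooth across the critical set. The next lemma is a form of \cite[Proposition 3.2]{XZ}. We give the proof in our notation.

\begin{lemma}\label{lem-div}
There is a function $\mathcal D\geq0$ such that, almost everywhere,
$$\dv X\geq m+\mathcal D,\qquad |X|\leq C(1+\sqrt{\mathcal D}),$$
where $C$ depends only on $m$ and on an upper bound for $\sigma$.
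\end{lemma}

\begin{proof}
Put $D_0=\re D_jf_{\bar j}$, $E_0=E_jf_{\bar j}$ and $\mathcal R=R_{i\bar j}f_{\bar i}f_j-(m+1)\sigma\geq0$. We have $\sigma_j=D_j+E_j-\xi f_j$ and
$$|f_{ij}|^2=|D_{ij}|^2-2D_0+\sigma^2,\qquad |f_{i\bar j}|^2=|E_{i\bar j}|^2-\frac{2\xi}\sigma E_0+1+N\sigma^2 .$$
On a K\"ahler manifold \eqref{eqf} gives $f_{ij\bar j}=N\sigma_i+R_{i\bar j}f_j$ and $f_{j\bar i\bar j}=N\sigma_{\bar i}$. Hence
\begin{align*}
\re D_{j,\bar j}&=|D_{ij}|^2+\mathcal R+(m-2)D_0+mE_0,\\
\re E_{j,\bar j}&=|E_{i\bar j}|^2+ND_0+(N-2\xi/\sigma)E_0,\\
-\re (Yf_j)_{,\bar j}&=-\dot Y(D_0+E_0)+\xi\sigma\dot Y-(N\sigma-1)Y=m-\dot Y(D_0+E_0).
\end{align*}
The coefficient of $D_0$ in $\dv X$ is $(m-2)a-\xi\dot a+Z-\dot Y$, which vanishes because $\xi\dot a=\dot Y-a$. The coefficient of $E_0$ is
$$ma+Z-\frac{2\xi}{\sigma}B-\xi\dot B-\dot Y=a+\dot Y-\frac{\xi}{N\sigma}(2Z+\sigma\dot Z),$$
which vanishes by \eqref{id1}. Therefore $\dv X=m+a\mathcal R+\mathcal D$, with
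$$\mathcal D=a|D_{ij}|^2+B|E_{i\bar j}|^2+\re\,(\dot aD_j+\dot BE_j)\overline{(D_j+E_j)} .$$

Take $e_1=\nabla f/|\nabla f|$, so that $D_j=\sqrt\sigma D_{1j}$ and $E_j=\sqrt\sigma E_{j\bar1}$. Since $a+B=2\dot Y/N$, \eqref{id2} gives
$$\tau^{N-1}\mathcal D\geq\sum_j\Big[(N+\tau^m)|D_{1j}|^2+\frac{\gamma_1}N|E_{j\bar1}|^2-\frac{2\gamma}N|D_{1j}||E_{j\bar1}|\Big].$$
Now $(\gamma/N)^2\leq(1-\frac1N)(N+\tau^m)\gamma_1/N$ and $\xi^{N-1}\gamma_1\geq Z$. It follows that
$$\mathcal D\geq \Big(1-\sqrt{1-1/N}\Big)\sum_j\big(|D_{1j}|^2+B|E_{j\bar1}|^2\big),$$
and this implies both assertions.
\end{proof}

Now let $\Omega$ be an isoperimetric region, and let $U$ be either $\Omega$ or $M\setminus\overline\Omega$. Let $\nu$ be the unit normal of $\Sigma$ that points into $U$. We define a constant $h$ and functions $k,\ell,y$ on $\Sigma$ by
$$nh=\operatorname{tr}\II=k+2N\ell,\qquad k=\II(J\nu,J\nu),\qquad y=k-\ell .$$
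Then
\begin{equation}\label{kl}
k=h+\frac{2N}ny,\qquad \ell=h-\frac yn,\qquad |\II|^2\geq k^2+2N\ell^2=nh^2+\frac{2N}ny^2 .
\end{equation}
Passing to the other side of $\Sigma$ replaces $(h,y)$ by $(-h,-y)$.

\begin{lemma}\label{lem-bar}
The problem $\Delta u=4Nu$ in $U$, $u=1$ on $\partial U$, has a positive solution $u\in C(\overline U)\cap C^\infty(U\cup\Sigma)$. The function $q=\sqrt\sigma=|\nabla f|/2$ is bounded in $U$, and $0<q\leq Q(h)$ on $\Sigma$.
\end{lemma}

\begin{proof}
Let $r$ be the distance to $\partial U$. Fix $h_0>h$ and let $\zeta'=-\zeta^2-4/m$, $\zeta(0)=h_0$. We have $\Ric\geq nK_*g$ and $K_*\geq4/m$, and nearest points of $\partial U$ are regular. By the comparison theorem for the distance to a hypersurface \cite{HK}, $\zeta$ is defined on $[0,\max_{\overline U} r]$ and $\Delta r\leq n\zeta(r)$ in $U$ in the barrier sense. Put $\varphi(r)=2\int_0^rQ(\zeta(s))\,ds$. By \eqref{Q}, $Q=Q(\zeta)$ satisfies $\zeta Q=Q^2-1/m$ and $(\zeta^2+4/m)\,dQ/d\zeta=Q^2+1/m$. Thus
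$$\Delta\varphi(r)\leq-2(Q^2+1/m)+2n(Q^2-1/m)=N\varphi'(r)^2-4 .$$
This says that $e^{-N\varphi(r)}$ is a subsolution, while $1$ is a supersolution. Perron's method gives a solution with $e^{-N\varphi(r)}\leq u\leq1$. It is unique, and it is smooth up to $\Sigma$. Since $0\leq1-u\leq Cr$, the interior gradient estimate on balls of radius comparable to $r$ shows that $\nabla u$ is bounded, and hence so is $q$. On $\Sigma$ the Hopf lemma gives $q>0$, and $f\leq\varphi(r)$ gives $q\leq Q(h_0)$. Let $h_0\to h$.
\end{proof}

For $q>0$ and $h,y\in\mathbb R$ define, with $\sigma=q^2$ and $k,\ell$ as in \eqref{kl},
\begin{equation}\label{F}
F(q,h,y)=qY+\sigma a\Big(k-q+\frac1q\Big)+2\sigma\dot Y(\ell-q).
\end{equation}

\begin{proposition}\label{pro}
Suppose that $\int_\Sigma y^2<\infty$, and let $q$ be as in Lemma \ref{lem-bar}. Then
\begin{equation}\label{fund}
2m|U|\leq\int_\Sigma F(q,h,y).
\end{equation}
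\end{proposition}

\begin{proof}
On $\Sigma$ take $e_1=\nu$. Then $f_1=q$, and $\nabla^2f=2q\,\II$ on $T\Sigma$. Hence $\sum_{i\geq2}f_{i\bar i}=Nq\ell$ and $\re f_{11}=f_{1\bar1}-qk$, so that
$$E_{1\bar1}=Nq(q-\ell),\qquad \re D_{11}=E_{1\bar1}+q^2-1-qk .$$
As $N(a+B)=2\dot Y$, we obtain $-\re X_1=q(Y-a\re D_{11}-BE_{1\bar1})=F(q,h,y)$. Lemma \ref{lem-div} and the divergence theorem now give
$$\int_U\eta_i^2(m+\mathcal D)\leq\frac12\int_\Sigma\eta_i^2F+C\int_U\eta_i|\nabla\eta_i|(1+\sqrt{\mathcal D}).$$
We absorb the term containing $\sqrt{\mathcal D}$ by Young's inequality and let $i\to\infty$, using \eqref{cut} and $|F|\leq C(1+|y|)$.
\end{proof}

\subsection{Inequalities on the comparison sphere}
For $\kappa>0$ and $h=\sqrt\kappa\cot\phi$, $0<\phi<\pi$, put
$$\Psi_\kappa(h)=\frac{2m}{\sqrt\kappa\,\sin^n\phi}\int_\phi^\pi\sin^ns\,ds .$$
This is $2m|U|/|\partial U|$ for the geodesic ball $U\subset\mathbb S^{2m}_\kappa$ with $\II=hg$ for the inner normal. Equivalently, $\Psi_\kappa(h)=2m\int\exp(n\int_0^r\zeta)\,dr$, where $\zeta'=-\zeta^2-\kappa$, $\zeta(0)=h$, and $r$ runs from $0$ to the blow-up time of $\zeta$. So $\Psi_\kappa(h)$ is decreasing in $\kappa$. We write $\Psi=\Psi_K$. It satisfies
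\begin{equation}\label{ode}
(h^2+K)\Psi'=2m+nh\Psi,\qquad \lim_{h\to-\infty}\Psi=0,\qquad \lim_{h\to+\infty}h^{-n}\Psi=1,
\end{equation}
the last limit being equivalent to \eqref{K}.

Set $\theta=1/11$ for $3\leq m\leq6$, and $\theta=1/13$ for $m\geq7$.

\begin{lemma}\label{lem-K}
For $m\geq3$,
\begin{equation}\label{Kb}
K<\Big(1+\frac1m\Big)\Big(1+\theta+\frac{1-\theta}m\Big).
\end{equation}
Moreover $\delta$ is less than $0.31$, $0.257$, $0.2165$, $0.188$, $0.1663$, $0.152$ for $m=2,\dots,7$ respectively, and $\delta<0.143$ for $m\geq8$.
\end{lemma}

\begin{proof}
For $m=2,\dots,7$ the values of $K^m$ are $\frac{16}3,\frac{32}5,\frac{256}{35},\frac{512}{63},\frac{2048}{231},\frac{4096}{429}$. So $K$ is less than $2.31$, $1.857$, $1.645$, $1.521$, $1.439$, $1.381$ respectively, which proves the lemma for $m\leq7$. When $m\geq7$ is replaced by $m+1$, the number $K^m$ is multiplied by $\frac{2m+2}{2m+1}<\frac{14}{13}$. The $m$-th power of the right side of \eqref{Kb} is $(\frac{14}{13})^m(1+\frac1m)^m(1+\frac6{7m})^m$, which is multiplied by at least $\frac{14}{13}$. This proves \eqref{Kb}. Since $K_*\geq1+\frac3{2m}+\frac3{4m^2}$, we get $\delta<\frac1{13}+\frac1{2m}+\frac9{52m^2}<0.143$ for $m\geq8$.
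\end{proof}

Note that $Y=\sum_{j=0}^N\binom m{j+1}\sigma^j$. We define a slightly smaller function by
\begin{equation}\label{W}
W=\begin{cases} Y-\sigma\tau/10,& m=2,\\[2pt]
\displaystyle Y-\frac\theta{m-2}\sum_{j=1}^N(N-j)\binom m{j+1}\sigma^j,& m\geq3.\end{cases}
\end{equation}

\begin{lemma}\label{lem-W}
For every $h\in\mathbb R$ we have $\Psi(h)>Q\,W(Q^2)$, where $Q=Q(h)$.
\end{lemma}

\begin{proof}
Put $\sigma=Q^2$ and $G(h)=(\Psi-QW)(h^2+K)^{-n/2}$. By \eqref{ode}, $G\to0$ as $h\to\pm\infty$, and $G'$ is a positive multiple of $2m+nhQW-(h^2+K)\frac{d}{dh}(QW)$. Multiplying by $\sigma+1/m$, we see that $G'$ has the sign of
$$R=2m\sigma+2+n\Big(\sigma^2-\frac1{m^2}\Big)W-\Big[\Big(\sigma-\frac1m\Big)^2+K\sigma\Big](W+2\sigma\dot W).$$
It suffices to show that $R$ is positive for small $\sigma>0$ and has at most one positive zero. Indeed, $G$ must then first increase and then decrease, so $G>0$.

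If $m=2$, then $K=4/\sqrt3$ and
$$10\,\xi^2R/\sigma=(46.5-20K)+(158-67K)\sigma+(184-79K)\sigma^2+(68-30K)\sigma^3 .$$
The signs of the coefficients are $+,+,+,-$, and Descartes' rule applies.

Let $m\geq3$. The coefficients of $W$ are $W_j=r_j\binom m{j+1}$, where $r_0=1$ and $r_j=1-\theta\frac{N-j}{m-2}$ for $j\geq1$. Put $W_{-1}=r_{-1}=1$. Then $R=\sum_{j=0}^NR_j\sigma^{j+1}$, with
\begin{align*}
R_j&=2(m-j)W_{j-1}-\Big(K-\frac2m\Big)(2j+1)W_j-\frac{2(m+j+1)}{m^2}W_{j+1}\\
&=(2j+1)W_j(\kappa_j-K),
\end{align*}
where
$$\kappa_j=\frac2m+\frac{2j+2}{2j+1}\,\frac{r_{j-1}}{r_j}-2\alpha_j\frac{r_{j+1}}{r_j},\qquad \alpha_j=\frac{1-(j+1)^2/m^2}{(j+2)(2j+1)} .$$
Since $r_1=1-\theta$, the number $\kappa_0$ is the right side of \eqref{Kb}. Also $\kappa_1\geq\frac2m+\frac{10}9+\frac8{9m^2}>\kappa_0$, because $r_1,r_2\leq1$ and $\theta<1/9$. Hence $R_0,R_1>0$.

By Descartes' rule it remains to check that $\kappa_j>\kappa_{j+1}$ for $2\leq j\leq m-2$. Put
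$$\lambda_j=\frac\theta{(m-2)r_j}\leq\frac1{10(m-2)}\leq\frac1{20},\qquad \epsilon_j=\frac2{(2j+1)(2j+3)}\geq\frac2{9(m-2)^2}.$$
Then $r_{j\pm1}/r_j=1\pm\lambda_j$, $\lambda_j-\lambda_{j+1}=\lambda_j\lambda_{j+1}$, and
$$2(\alpha_j-\alpha_{j+1})=\frac{4j+7+(j^2+j-1)/m^2}{(j+2)(j+3)}\,\epsilon_j\leq\frac45\epsilon_j .$$
Consequently
\begin{align*}
\kappa_j-\kappa_{j+1}&=(1-\lambda_j)\epsilon_j-2(1+\lambda_j)(\alpha_j-\alpha_{j+1})-\lambda_j\lambda_{j+1}\Big(\frac{2j+4}{2j+3}+2\alpha_{j+1}\Big)\\
&\geq0.11\,\epsilon_j-\frac{0.012}{(m-2)^2}>0 .\qedhere
\end{align*}
\end{proof}

\section{Proof of Theorem \ref{Thm1}}

We shall apply \eqref{fund} on both sides of a suitable isoperimetric hypersurface. The following pointwise estimate compares its integrand with the sphere. It is needed for both signs of $h$.

\begin{lemma}\label{lem-main}
For every $h\in\mathbb R$ there are constants $\mu_1,\mu_2>0$ such that
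\begin{equation}\label{main}
F(q,h,y)<\Psi(h)+\mu_1y+\mu_2\Big(y^2-\frac{n^2\delta}{2N}\Big)
\end{equation}
for all $0<q\leq Q(h)$ and all $y\in\mathbb R$.
\end{lemma}

\begin{proof}
Fix $h$ and $Q=Q(h)$. We regard functions of $\sigma$ also as functions of $s=\sqrt\sigma\in(0,Q]$. A prime denotes $d/ds$, and a subscript $Q$ denotes the value at $s=Q$. Put
\begin{gather*}
c=\sigma(a+2\dot Y)=m\sigma a+\sigma Z,\qquad b=\frac{n\sigma a-c}2=\sigma\sum_{i=1}^N(m-i)\xi^{i-2},\\
w=\frac{a+\sigma\dot a}{\dot c},\qquad \varepsilon=\frac1m-w,\qquad H=s-\frac ws,\qquad \rho=1+\frac{\sigma\dot Z}Z .
\end{gather*}
By \eqref{id2},
\begin{equation}\label{z}
\frac1{mw}=1+z,\qquad z=\frac{\gamma_1}{m(N+\tau^m)}\in\Big(0,\frac Nm\Big),
\end{equation}
and $z$ is increasing. Hence $w$ is decreasing, $1/n<w<1/m$, and $H'\geq1+w/\sigma$. Write $F_0(s)=F(s,h,0)$ and $\beta=2b/n$. From \eqref{F} and \eqref{Q} we find
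\begin{equation}\label{F0}
F(s,h,y)=F_0+\beta y,\qquad F_0'=(h-H)c',\qquad F_0(Q)=QY_Q-\frac{QZ_Q}m .
\end{equation}
Since $H(0+)=-\infty$ and $H_Q>h$, the function $F_0$ attains its maximum at the unique $s_0\in(0,Q)$ with $H(s_0)=h$.

\smallskip
{\it Step 1: the dependence on $y$.} We have $0<\beta'=(w-\frac1n)c'\leq\frac N{nm}c'$. Moreover $\beta'\leq\frac4nTH'$, where
$$T=\sup_{0<s\leq Q}\frac{s\,\sigma\dot b}{\sigma+w}.$$
Thus $|\beta-\beta(s_0)|\leq\frac4nT|H-h|$. Both $\beta-\beta(s_0)$ and $H-h$ have the sign of $s-s_0$, so
$$\big(\beta(q)-\beta(s_0)\big)^2=2\int_{s_0}^q\big(\beta-\beta(s_0)\big)\beta'\,ds\leq\frac{8NT}{n^2m}\big(F_0(s_0)-F_0(q)\big).$$
Take $\mu_1=\beta(s_0)>0$ and $\mu_2=2NT/(n^2m)$. Young's inequality gives
\begin{equation}\label{step1}
F(q,h,y)\leq F_0(s_0)+\frac{\delta T}m+\mu_1y+\mu_2\Big(y^2-\frac{n^2\delta}{2N}\Big).
\end{equation}

\smallskip
{\it Step 2: the maximum of $F_0$.} Suppose that $t>0$ is a constant with
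\begin{equation}\label{t}
\rho\,\varepsilon\leq t(\sigma+w)\qquad\text{on }(0,Q].
\end{equation}
We claim that
\begin{equation}\label{step2}
F_0(s_0)\leq QY_Q-\Lambda(t)\frac{QZ_Q}m,\qquad\text{where }\Lambda(t)=\frac{1-e^{-2t}}{2t}.
\end{equation}
Let $P=\sigma Z/(mQ)$, so that $P'=\varepsilon c'/Q$ and $P'/P=2\rho/s$. By \eqref{t} and the monotonicity of $w$,
$$\log\frac{P_Q}{P(s)}\leq\frac{2t}{\varepsilon(s)}(Q-s)\Big(Q+\frac{w(s)}s\Big).$$
Since $Q(H-h)=\varepsilon-(Q-s)(Q+w/s)$, it follows that
$$-F_0'=(H-h)c'\leq\Big(1-\frac1{2t}\log\frac{P_Q}P\Big)P' .$$
Therefore
$$F_0(s_0)-F_0(Q)\leq P_Q\int_0^1\Big(1+\frac{\log p}{2t}\Big)_+dp=(1-\Lambda(t))P_Q,$$
and \eqref{step2} follows from \eqref{F0}.

Put $L=m(Y_Q-W_Q)/Z_Q$. In view of \eqref{step1}, \eqref{step2} and Lemma \ref{lem-W}, it remains to find $t$ satisfying \eqref{t} and
\begin{equation}\label{goal}
L+\frac{\delta T}{QZ_Q}\leq\Lambda(t).
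\end{equation}

\smallskip
{\it Step 3: the case $m=2$.} Here $b=Z=\sigma\tau$, $\rho=1+\tau$, $w=\frac{1+\tau^2}{3+\tau^2}$ and $L=1/5$. We compute
$$\sigma+w=\frac{3-2\tau+\tau^2}{\tau(3+\tau^2)}\geq\frac12,\qquad \frac{\rho\,\varepsilon}{\sigma+w}=\frac{\tau(1+\tau)(1-\tau^2)}{2(3-2\tau+\tau^2)}\leq\frac{\tau(1-\tau^2)}2<\frac15 .$$
Also $\sigma\dot b=\sigma\tau^2\leq Z$, so that $T\leq2QZ_Q$. Thus \eqref{goal} holds with $t=1/5$, because $\frac15+2\delta<0.82<\Lambda(1/5)$.

\smallskip
{\it Step 4: the case $m\geq3$.} Put
$$x=m\sigma,\qquad \chi=\frac{3+x}{3+3x+x^2}\in(0,1).$$
Then $\chi$ is decreasing, $x\chi$ is increasing, and
\begin{equation}\label{chi}
(1+x)\chi=1+\frac x{3+3x+x^2}\leq1+\frac1{3+2\sqrt3}<1.16 .
\end{equation}
The inequality $1-\tau^i\leq i\sigma\tau$ gives $\gamma_1\leq\frac13m(m^2-1)\sigma\tau$. As $N+\tau^m\geq m\tau$, we obtain $z\leq x/3$ in \eqref{z}. Hence
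$$m\varepsilon\leq\frac x{3+x},\qquad m(\sigma+w)\geq\frac1\chi .$$
By \eqref{YaZ}, $\sigma\dot Z/Z=1+\sigma\tau(\bar\imath-2)$, where $\bar\imath$ is the mean of $i\in\{1,\dots,N\}$ with the weights $i(m-i)\xi^i$. This mean is nondecreasing in $\xi$, so $m/2\leq\bar\imath\leq N$. It follows that $\rho\leq2+x$, and also that $\sigma\dot Z/Z\geq1/2$, which means that $Z/s$ is nondecreasing. In particular
$$\frac{\rho\,\varepsilon}{\sigma+w}\leq\frac{x(2+x)}{3+x}\chi=1-\chi,$$
and \eqref{t} holds with $t=1-\chi_Q$.

In the same way $Z/b$ is the mean of $i$ with the weights $(m-i)\xi^i$, so $\frac{m+1}3\leq Z/b\leq N$. Hence
$$\sigma\dot b=b+\sigma\tau(Z-2b)\leq\Big(\frac3{m+1}+\frac{m-3}{m-1}\sigma\Big)Z .$$
For any constants $A_0\geq\frac{3m}{m+1}\delta$ and $A_1\geq\frac{m-3}{m-1}\delta$ we get
$$\frac{\delta s\,\sigma\dot b}{\sigma+w}\leq(A_0+A_1x)\,\sigma\chi\,\frac Zs ,$$
and the right side is increasing in $s$. From now on $x$ and $\chi$ denote the values at $s=Q$. We have reduced \eqref{goal} to
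\begin{equation}\label{goal2}
L+(A_0+A_1x)\chi\leq\Lambda(1-\chi).
\end{equation}
The function $\Lambda(t)=\int_0^1e^{-2tp}dp$ is convex. Its tangent lines at $t=5/8$ and at $t=1$ give
\begin{equation}\label{tan}
\Lambda(1-\chi)\geq0.4+0.45\chi,\qquad \Lambda(1-\chi)\geq0.43+0.29\chi .
\end{equation}

Suppose first that $m\geq4$. Since $a\leq1+\sum_{i<N}\xi^i$, expanding in powers of $\sigma$ gives
$$Z\geq\sum_{j=1}^N\Big(\frac j{j+2}+\frac1m\Big)(N-j)\binom m{j+1}\sigma^j .$$
Comparing with \eqref{W}, we obtain $L\leq\frac{3\theta m^2}{(m-2)(m+3)}$, which is at most $3\theta$ when $m\geq6$. With Lemma \ref{lem-K} this leads to the following admissible values.
$$\begin{array}{c|cccc}
m&4&5&6&\geq7\\ \hline
A_0&0.520&0.470&0.430&0.430\\
A_1&0.073&0.094&0.100&0.143\\
\text{upper bound for }L&0.312&0.285&0.273&0.231
\end{array}$$
In each column $L+1.16A_1<0.4$ and $A_0-A_1<0.45$. So \eqref{goal2} follows from \eqref{chi} and the first inequality in \eqref{tan}.

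If $m=3$, we take $A_0=0.579$ and $A_1=0$. Here $Z=2\sigma(1+\tau)$ and $Y-W=3\sigma/11$, so that
$$L=\frac9{22}-\frac{27}{22(6+x)} .$$
For $x\leq1$ we have $L<0.234$, and \eqref{goal2} follows from the first inequality in \eqref{tan}. For $x\geq1$ we have $6+x\leq\frac72(1+x)$, so $L\leq0.41-0.3\chi$ by \eqref{chi}, and \eqref{goal2} follows from the second one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm1}]
By \eqref{zhang}, \eqref{K} and \eqref{small}, the ratio $I_M/I_K$ has a limit at least $1$ at both ends of $(0,1)$. For $M=\CP^m$ this limit is $1$, which shows that $K$ cannot be increased.

Suppose that $I_M\leq I_K$ somewhere in $(0,1)$. Then the ratio attains its infimum at some $v\in(0,1)$. In other words, there is $0<\kappa\leq K$ such that $I_M\geq I_\kappa$, with equality at $v$. Let $\Omega$ be an isoperimetric region of volume $v|M|$, and let $h$ and $y$ be the quantities attached to $U=M\setminus\overline\Omega$.

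Let $\phi/\sqrt\kappa$ be the radius of the ball of relative volume $v$ in $\mathbb S^{2m}_\kappa$. Then $I_\kappa'(v)=n\sqrt\kappa\cot\phi$ and $-I_\kappa(v) I_\kappa''(v)=n\kappa/\sin^2\phi$. The first part of \eqref{var} gives $h=\sqrt\kappa\cot\phi$. Since $|\Sigma|=I_\kappa(v)|M|$, it follows that
\begin{equation}\label{vol}
\frac{2m|M\setminus\Omega|}{|\Sigma|}=\Psi_\kappa(h)\geq\Psi(h),\qquad \frac{2m|\Omega|}{|\Sigma|}=\Psi_\kappa(-h)\geq\Psi(-h).
\end{equation}
The right side of the second part of \eqref{var} equals $n(h^2+\kappa)$. By \eqref{kl} and $\Ric\geq nK_*g$ we obtain
\begin{equation}\label{y2}
\frac1{|\Sigma|}\int_\Sigma y^2\leq\frac{n^2}{2N}(\kappa-K_*)\leq\frac{n^2\delta}{2N}.
\end{equation}

Apply Proposition \ref{pro} to $U=M\setminus\overline\Omega$. By Lemma \ref{lem-bar} we may estimate the integrand by \eqref{main}. Using \eqref{vol} and \eqref{y2}, we arrive at
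$$\Psi(h)|\Sigma|\leq\int_\Sigma F(q,h,y)<\Psi(h)|\Sigma|+\mu_1\int_\Sigma y .$$
Hence $\int_\Sigma y>0$. The same argument applies to $U=\Omega$, with $(-h,-y)$ in place of $(h,y)$, and gives $\int_\Sigma y<0$. This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
If $I_M\geq I_\kappa$, then the symmetric decreasing rearrangement of $|\psi|$ onto $\mathbb S^{2m}_\kappa$ preserves the normalized $L^p$ norms and does not increase the normalized Dirichlet integral \cite{BeMe,Il}. On $\mathbb S_\kappa^{2m}$, inequality \eqref{sob} holds with $A=1/(m(m-1)\kappa)$, see \cite{Au,BV}. So it holds on $M$ with the same constant, and by Theorem \ref{Thm1} we may take $\kappa=K$.

If $M$ is not $\CP^m$, then \eqref{zhang} is strict. By \eqref{small} and Theorem \ref{Thm1} we then have $\inf I_M/I_K>1$, so some $\kappa>K$ is admissible and the constant can be lowered. Finally, test functions concentrating at a point show \cite{Au} that on any $M$ the inequality \eqref{sob} forces
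$$A\geq\frac1{m(m-1)}\Big(\frac{|M|}{|\mathbb S_1^{2m}|}\Big)^{1/m}.$$
For $M=\CP^m$ the right side equals $1/(m(m-1)K)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Au} T. Aubin, \emph{Probl\`emes isop\'erim\'etriques et espaces de Sobolev}, J. Differential Geom. 11 (1976), 573--598.

\bibitem{BM} F. Baudoin and O. Munteanu, \emph{Improved Beckner--Sobolev inequalities on K\"ahler manifolds}, J. Geom. Anal. 31 (2021); arXiv:1905.06781.

\bibitem{BP} C. Bavard and P. Pansu, \emph{Sur le volume minimal de $\mathbb R^2$}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986), 479--490.

\bibitem{Ba} V. Bayle, \emph{A differential inequality for the isoperimetric profile}, Int. Math. Res. Not. 2004, no. 7, 311--342.

\bibitem{BBG} P. B\'erard, G. Besson and S. Gallot, \emph{Sur une in\'egalit\'e isop\'erim\'etrique qui g\'en\'eralise celle de Paul L\'evy--Gromov}, Invent. Math. 80 (1985), 295--308.

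\bibitem{BeMe} P. B\'erard and D. Meyer, \emph{In\'egalit\'es isop\'erim\'etriques et applications}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 513--541.

\bibitem{BV} M.-F. Bidaut-V\'eron and L. V\'eron, \emph{Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations}, Invent. Math. 106 (1991), 489--539.

\bibitem{Ch} S. Chakraborty, \emph{Sobolev inequalities on K\"ahler manifolds}, arXiv:2602.18337.

\bibitem{CWW} S. Chakraborty, X. Wang and T. Wu, \emph{Spectral improvements of geometric inequalities on closed K\"ahler manifolds}, arXiv:2609.03287.

\bibitem{Fu} K. Fujita, \emph{Optimal bounds for the volumes of K\"ahler--Einstein Fano manifolds}, Amer. J. Math. 140 (2018), 391--414.

\bibitem{Gr} M. Gromov, \emph{Paul L\'evy's isoperimetric inequality}, Appendix C in Metric Structures for Riemannian and Non-Riemannian Spaces, Birkh\"auser, 1999.

\bibitem{HK} E. Heintze and H. Karcher, \emph{A general comparison theorem with applications to volume estimates for submanifolds}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978), 451--470.

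\bibitem{Il} S. Ilias, \emph{Constantes explicites pour les in\'egalit\'es de Sobolev sur les vari\'et\'es riemanniennes compactes}, Ann. Inst. Fourier 33 (1983), 151--165.

\bibitem{JL} D. Jerison and J. M. Lee, \emph{Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem}, J. Amer. Math. Soc. 1 (1988), 1--13.

\bibitem{Liu} G. Liu, \emph{K\"ahler manifolds with Ricci curvature lower bound}, Asian J. Math. 18 (2014); arXiv:1108.4232.

\bibitem{Mo} F. Morgan, \emph{Regularity of isoperimetric hypersurfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. 355 (2003), 5041--5052.

\bibitem{MR} F. Morgan and M. Ritor\'e, \emph{Isoperimetric regions in cones}, Trans. Amer. Math. Soc. 354 (2002), 2327--2339.

\bibitem{Ob} M. Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. 6 (1971), 247--258.

\bibitem{Ou} Q. Ou, \emph{On the classification of entire solutions to the critical $p$-Laplace equation}, arXiv preprint, 2022.

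\bibitem{Ros} A. Ros, \emph{Compact hypersurfaces with constant higher order mean curvatures}, Rev. Mat. Iberoamericana 3 (1987), 447--453.

\bibitem{XZ} Y. Xiao and L. Zhou, \emph{Volume comparison and spectral pinching for K\"ahler manifolds with positive Ricci curvature}, arXiv:2612.50259.

\bibitem{Zh} K. Zhang, \emph{On the optimal volume upper bound for K\"ahler manifolds with positive Ricci curvature (with an appendix by Y. Liu)}, Int. Math. Res. Not. 2022, no. 8, 6135--6156.

\end{thebibliography}

\end{document}
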